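# Rigidity and equidistribution along curves for rational maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an analogue for rational maps of the Ratner–Shah theorems on circles and curves. Let $f$ be a non-Lattès rational map whose critical points are all strictly preperiodic. On every smooth curve, almost every point either falls into a fixed invariant real algebraic curve, or equidistributes for the absolutely continuous invariant measure. For almost every Collet–Eckmann map whose Julia set is the sphere, almost every point of every rectifiable curve equidistributes. Both results rest on a classification of the invariant measures that decompose along analytic arcs. This classification holds for every non-integrable rational map.

## 1. Introduction

Let $f$ be a rational map of degree $d\ge2$ whose critical points are all strictly preperiodic. Its Julia set is the Riemann sphere $\hat{\mathbb C}$, and it has a unique invariant probability measure $m$ that is absolutely continuous with respect to area. Call a point $z$ *generic* if
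$$\frac1n\sum_{j=0}^{n-1}\delta_{f^j(z)}\longrightarrow m$$
in the weak-$*$ topology.

We want to know whether almost every point of a *prescribed curve*, such as the real line or the unit circle, is generic. Birkhoff's theorem does not see a curve. Dimension estimates do not help either, since the non-generic points form a set of Hausdorff dimension $2$. There is also an obvious obstruction: when $f$ has real coefficients, no real point is generic.

We show that all obstructions are algebraic. If $f$ is not a Lattès map, there is a forward invariant real algebraic set $\mathcal C_f\subsetneq\hat{\mathbb C}$, possibly empty, with the following properties.

- (a) **Rigidity.** An ergodic invariant measure which is an average of length measures on analytic arcs is either equal to $m$ or carried by $\mathcal C_f$.
- (b) **Equidistribution.** On every smooth curve, almost every point either is generic or is mapped into $\mathcal C_f$ by an iterate of $f$.

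Statement (a) needs *no assumption on the critical points*, once it is restricted to measures with positive Lyapunov exponent. Statement (b) extends to a set of rational maps of *positive Lebesgue measure*, for which $\mathcal C_f$ is empty and the curve need only be rectifiable.

*Related works.* In Sullivan's dictionary, the maps above correspond to cocompact Kleinian groups. For such a group, Ratner [Ra] and Shah [S1] proved that the orbit of a circle is closed or dense. Shah [S2] then described the limit distribution of analytic curves under the geodesic flow. McMullen–Mohammadi–Oh [MMO] obtained a version for circles in infinite volume. Chaika–Eskin [CE] and Frączek–Shi–Ulcigrai [FSU] proved genericity of almost every point on certain curves in moduli spaces and homogeneous spaces. All these results use the action of a Lie group.

For rational maps, Lyubich–Minsky [LM] constructed laminations that play the role of hyperbolic $3$-manifolds, and Glutsyuk [G] studied the density of their horospheres. Horospheres correspond to open subsets of the sphere rather than to curves. The counterpart of a closed orbit of circles is an invariant analytic curve, whose study was proposed by Fatou [F]. The closest result to ours is due to Eremenko [E]. He showed that an analytic Jordan curve in the Julia set, mapped non-injectively to itself and containing a repelling cycle, is algebraic unless $f$ is a Lattès map. *We treat curves with no invariance property, and determine the statistics of their points.* We know of no earlier result of this kind for a non-Lattès map whose Julia set is the sphere.

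Brown–Rodriguez Hertz [BRH] and Brown–Eskin–Filip–Rodriguez Hertz [BEFRH] obtained non-homogeneous measure rigidity for diffeomorphisms by drift arguments. We take a different route. A singular planar measure cannot decompose along two transverse families of curves, by Alberti–Csörnyei–Preiss [ACP] and De Philippis–Rindler [DR]. De Philippis–Marchese–Merlo–Pinamonti–Rindler [DMMPR] extended this to Carnot groups. Applying their theorem in jet spaces of every order, we find a single analytic curve through almost every point.

We then show that this curve is algebraic. Here we adapt two known ideas. The first is the passage to a non-hyperbolic Riemann surface, used by Eremenko [E] and Buff–Epstein [BE]. The second is the combination of Levin's theorem [L] with the five islands theorem, used by Dujardin–Favre–Gauthier [DFG].

### 1.1. Two applications

On a curve, "almost every" refers to arc length. Arcs of class $C^1$ or better are assumed to have non-vanishing derivative.

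**Theorem 1.1** (Postcritically finite maps). *Let $f$ be a non-Lattès rational map whose critical points are all strictly preperiodic. There is a real algebraic set $\mathcal C_f\subsetneq\hat{\mathbb C}$ with $f(\mathcal C_f)\subset\mathcal C_f$ such that every real-analytic arc $\gamma$ satisfies one of the following:*

1. *$f^n(\gamma)\subset\mathcal C_f$ for some $n\ge0$;*
2. *almost every point of $\gamma$ is generic.*

*In particular, the second case holds for every non-algebraic analytic arc, and for all but countably many circles.*

A Collet–Eckmann map with Julia set $\hat{\mathbb C}$ also has a unique absolutely continuous invariant probability measure, so generic points make sense. These maps form a set of positive Lebesgue measure in the space $\mathrm{Rat}_d$ of rational maps of degree $d$, by Aspenberg [A], following Rees [Re].

**Theorem 1.2** (Collet–Eckmann maps). *Let $d\ge2$. For Lebesgue almost every Collet–Eckmann map $f\in\mathrm{Rat}_d$ with Julia set $\hat{\mathbb C}$, the non-generic points meet every rectifiable curve in a set of zero length.*

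### 1.2. Main results

Let $f$ be any rational map of degree $d\ge2$, with Julia set $J$ and measure of maximal entropy $\mu$. Following [DFG], call $f$ *integrable* if it is a Lattès map, or is conjugate to a power map or, up to sign, to a Chebyshev polynomial.

For a meromorphic function $u$, put $\tilde u(w)=\overline{u(\bar w)}$. Let $\tilde\mu$ be the measure of maximal entropy of $\tilde f$. Set
$$X=\hat{\mathbb C}\times\hat{\mathbb C},\qquad F=(f,\tilde f):X\to X,\qquad \iota(z)=(z,\bar z),$$
so that $F\circ\iota=\iota\circ f$. The two projections of $X$ are $\pi_1,\pi_2$.

**Definition 1.3** (Special curves). An irreducible algebraic curve $Z\subset X$ is *special* if its normalization has genus at most $1$ and satisfies $\pi_1^*\mu=\pi_2^*\tilde\mu$. We let $\mathcal C_f$ be the set of $z\in\hat{\mathbb C}$ such that $\iota(z)$ lies on a special curve.

For instance, if $f$ is real, then the diagonal is special and $\mathbb R\subset\mathcal C_f$. When $f$ is not integrable, there are only finitely many special curves, and $\mathcal C_f$ is a proper forward invariant real algebraic set (Lemma 3.4).

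**Definition 1.4** (Arc measures). Let $\Delta=\{|w|<2\}$. For a holomorphic map $\Psi:\Delta\to\hat{\mathbb C}$, let $\lambda_\Psi$ be the image under $\Psi$ of Lebesgue measure on $[0,1]$. An *arc measure* is a measure of the form $\nu=\int\lambda_\Psi\,dQ(\Psi)$, where $Q$ is a Borel probability measure on the non-constant such maps. We say that $Q$ *represents* $\nu$.

**Theorem 1.5** (Rigidity). *Let $f$ be a non-integrable rational map. Let $\nu$ be an ergodic $f$-invariant arc measure with positive Lyapunov exponent. Then either $\nu$ is absolutely continuous with respect to area, or $\nu(\mathcal C_f)=1$.*

Recall that $f$ is *topologically Collet–Eckmann* (TCE) if there are $r>0$ and $\theta<1$ with the following property: for $z\in J$ and $n\ge1$, every component of $f^{-n}(B(z,r))$ has diameter at most $\theta^n$. The map is *semi-hyperbolic* if it has no parabolic cycle and no recurrent critical point in $J$.

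Collet–Eckmann maps and semi-hyperbolic maps are TCE. For a TCE map, every invariant probability measure on $J$ has positive Lyapunov exponent; see [PRS] for these facts. If moreover $J=\hat{\mathbb C}$, there is a unique absolutely continuous invariant probability measure $m$, by [PRL].

Write $\mathcal L(z)$ for the set of limit points of $\frac1n\sum_{j<n}\delta_{f^j(z)}$.

**Theorem 1.6** (Equidistribution). *Let $f$ be a non-Lattès TCE map with $J=\hat{\mathbb C}$, and let $\gamma$ be a rectifiable curve. For almost every $z\in\gamma$, the following hold.*

1. *Every $\nu\in\mathcal L(z)$ is a convex combination of $m$ and of an atom-free measure carried by $\mathcal C_f$. In particular, $z$ is generic if $\mathcal C_f$ is finite.*
2. *Suppose that $f$ is semi-hyperbolic and that $\gamma$ is a $C^{1+\alpha}$ arc for some $\alpha>0$. Then either $z$ is generic, or $f^n(z)\in\mathcal C_f$ for some $n$.*

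**Remark 1.7** (Lattès maps). They must be excluded, since some of them have non-algebraic invariant analytic curves [E, Example 2].

**Remark 1.8** (Limitations). Our statements concern time averages and come with no rate. If $f$ is TCE but not semi-hyperbolic, and $\mathcal C_f$ is infinite, we obtain item 1 only.

### 1.3. Structure of the paper

Section 2 reduces Theorems 1.5 and 1.6 to four propositions. Section 3 contains preliminaries. The four propositions are proved in Sections 4 to 7, and Theorems 1.1 and 1.2 are deduced in Section 8.

## 2. Notations and strategy

### 2.1. Notations and conventions

Distances, diameters, balls $B(z,r)$ and the derivative $|Df|$ on $\hat{\mathbb C}$ are spherical. Euclidean discs are written $D(w,r)$, and $\mathbb D=D(0,1)$. Spaces of holomorphic maps carry the topology of locally uniform convergence. The Lyapunov exponent of $\nu$ is $\chi(\nu)=\int\log|Df|\,d\nu$. The positive constants $c,C$ may change from line to line.

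The measure $\mu$ has support $J$ and continuous local potentials. For some $a>0$, it satisfies
$$f^*\mu=d\mu,\qquad \mu(B(z,r))\le Cr^a. \tag{1}$$
For a holomorphic map $u$, the pull-back $u^*\mu$ is defined through potentials, and so depends continuously on $u$. It vanishes if $u$ is constant. Otherwise $u^*\mu(E)=\int\#(E\cap u^{-1}(z))\,d\mu(z)$. In all cases $\mu(u(E))\le u^*\mu(E)$.

A *curve germ* at $z$ is a germ of a non-singular real-analytic curve through $z$. A field of curve germs is measurable if its jets of all orders are measurable.

### 2.2. Strategy of proof

**Step I.** We replace the orbit of a point of the curve by a sequence of macroscopic images of small pieces of the curve.

**Proposition 2.1** (Limit measures). *Let $f$ be TCE with $J=\hat{\mathbb C}$, and let $\gamma$ be a $C^1$ arc. For almost every $z\in\gamma$ and every $\nu\in\mathcal L(z)$, almost all ergodic components of $\nu$ are arc measures.*

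**Step II.** The arcs of a singular arc measure never cross or branch at a typical point. This step involves no dynamics. When $\Psi$ is not critical at $s\in[0,1]$, let $C(\Psi,s)$ be the image under $\Psi$ of the germ of $\mathbb R$ at $s$.

**Proposition 2.2** (Unique germ). *Let $\nu$ be an arc measure that is singular with respect to area. There is a measurable field of curve germs $z\mapsto C_z$ such that, for every $Q$ representing $\nu$,*
$$C(\Psi,s)=C_{\Psi(s)}\qquad\text{for }(Q\otimes\mathrm{Leb})\text{-almost every }(\Psi,s).$$

**Step III.** An invariant field of curve germs is algebraic.

**Proposition 2.3** (Algebraicity). *Let $f$ be non-integrable, and let $\nu$ be an ergodic invariant probability measure of positive entropy. Suppose there is a measurable field of curve germs with $f(C_z)=C_{f(z)}$ for $\nu$-almost every $z$. Then $\nu(\mathcal C_f)=1$.*

*Proof of Theorem 1.5.* Images and preimages under $f$ of sets of zero area have zero area. So both parts of the Lebesgue decomposition of $\nu$ are invariant, and by ergodicity we may assume that $\nu$ is singular.

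Let $Q$ represent $\nu$. The image of $Q$ under $\Psi\mapsto f\circ\Psi$ represents $f_*\nu=\nu$. Hence the field given by Proposition 2.2 satisfies $f(C_z)=C_{f(z)}$ almost everywhere.

An arc measure vanishes on sets of zero length, so $\dim_H\nu\ge1$. For ergodic measures with $\chi(\nu)>0$, the volume lemma states that $h(\nu)=\chi(\nu)\dim_H\nu$ [PU, Chapter 11]. Thus $\nu$ has positive entropy, and Proposition 2.3 applies. ∎

**Step IV.** Orbits that miss $\mathcal C_f$ do not spend a positive proportion of time arbitrarily close to it.

**Proposition 2.4** (Non-concentration). *Let $f$ be semi-hyperbolic and not Lattès, with $J=\hat{\mathbb C}$. Let $\gamma$ be a $C^{1+\alpha}$ arc. For almost every $z\in\gamma$ whose orbit misses $\mathcal C_f$, every $\nu\in\mathcal L(z)$ satisfies $\nu(\mathcal C_f)=0$.*

*Proof of Theorem 1.6.* Up to a set of zero length, a rectifiable curve is covered by countably many $C^1$ arcs. By Proposition 2.1 and Theorem 1.5, almost every ergodic component of $\nu$ is either $m$ or an arc measure carried by $\mathcal C_f$. Arc measures have no atoms, and item 1 follows. Item 2 then follows from Proposition 2.4. ∎

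## 3. Basic properties

### 3.1. Local symmetries

In §3.1 and §3.2, the map $f$ is not integrable. We use two known theorems.

**Theorem 3.1** (Levin [L]; see [DFG, Corollary 2.4]). *Let $U$ be a connected open set meeting $J$. Only finitely many holomorphic maps $\sigma:U\to\hat{\mathbb C}$ satisfy $\sigma^*\mu=\mu$ on $U$.*

The same holds for the equation $\sigma^*\tilde\mu=\mu$. Indeed, fix a solution $\sigma_0$, and a disc $U'\subset U$ meeting $J$ on which $\sigma_0$ is injective. Then apply Theorem 3.1 to $\tilde f$ and to the maps $\sigma\circ\sigma_0^{-1}$ on $\sigma_0(U')$.

Fix five discs $D_1,\dots,D_5$ that meet $J$ and have disjoint closures.

**Theorem 3.2** (Ahlfors' five islands theorem; see [B]). *Let $u$ be meromorphic on a punctured disc, with an essential singularity at the puncture. Then $u$ has a holomorphic right inverse on one of the discs $D_i$.*

**Lemma 3.3.** *There is an integer $n_*$ with the following property. Let $u,v$ be meromorphic functions on a connected Riemann surface, and suppose that $u$ has an essential singularity at a puncture. If $f^n\circ u=f^n\circ v$ for some $n$, then $f^{n_*}\circ u=f^{n_*}\circ v$.*

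*Proof.* Consider the holomorphic maps $\sigma$, defined on one of the $D_i$, such that $f^n\circ\sigma=f^n$ for some $n$. By (1) they satisfy $\sigma^*\mu=\mu$, so there are finitely many of them. Hence a single exponent $n_*$ works for all of them.

Now let $\tau$ be a right inverse of $u$ on some $D_i$. The map $\sigma=v\circ\tau$ is of the kind just considered. Thus $f^{n_*}\circ v=f^{n_*}\circ u$ on the open set $\tau(D_i)$, and therefore everywhere. ∎

### 3.2. Special curves

For an irreducible algebraic curve $Z\subset X$, let $\beta_Z=\pi_1^*\mu-\pi_2^*\tilde\mu$, a signed measure on the normalization of $Z$. Its total mass is $\deg\pi_1-\deg\pi_2$. So on a special curve the two projections have the same positive degree. By (1), the map induced by $F$ between normalizations satisfies
$$F^*\beta_{F(Z)}=d\,\beta_Z. \tag{2}$$

**Lemma 3.4.**

1. *There are finitely many special curves.*
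2. *If $Z$ is special, so is $F(Z)$.*
3. *If $F(Z)$ is special and the normalization of $Z$ has genus at most $1$, then $Z$ is special.*

*In particular, $\mathcal C_f$ is a proper real algebraic subset of $\hat{\mathbb C}$, and $f(\mathcal C_f)\subset\mathcal C_f$.*

*Proof.* The normalization of a special curve $Z$ is a sphere or a torus. So there is a holomorphic map $(u,v):\mathbb C\to Z$ with $u$ transcendental, and it satisfies $u^*\mu=v^*\tilde\mu$. Let $\tau$ be a right inverse of $u$ on some $D_i$. Then $\sigma=v\circ\tau$ satisfies $\sigma^*\tilde\mu=\mu$, and $Z$ is the Zariski closure of the graph of $\sigma$. There are finitely many such maps $\sigma$, which proves item 1.

Items 2 and 3 follow from (2), since a non-constant holomorphic map does not increase the genus. Finally, $\mathcal C_f\ne\hat{\mathbb C}$ because $\iota(\hat{\mathbb C})$ is Zariski dense in $X$. ∎

### 3.3. A compact family

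In this subsection we assume only that $J=\hat{\mathbb C}$. Let $\mathcal K$ be the set of holomorphic maps $\Psi:\Delta\to\hat{\mathbb C}$ with $\Psi^*\mu(\Delta)\le1/2$, constants included. Put $\Delta'=\{|w|\le3/2\}$ and
$$\varepsilon_N=\sup\{\operatorname{diam}\Psi(\Delta'):\ \Psi\in\mathcal K,\ \Psi^*\mu(\Delta)\le d^{-N}\}.$$

**Lemma 3.5.** *The family $\mathcal K$ is compact and uniformly Lipschitz on $\Delta'$. Moreover, $\varepsilon_N\to0$.*

*Proof.* Each $\Psi\in\mathcal K$ omits a set of $\mu$-measure at least $1/2$. By (1), this set contains three points whose mutual distances are at least some fixed $c>0$. So $\mathcal K$ is normal by Montel's theorem, and hence uniformly Lipschitz on $\Delta'$. It is closed because $\Psi\mapsto\Psi^*\mu(\Delta)$ is lower semicontinuous.

If $\Psi_n\to\Psi$ and $\Psi_n^*\mu(\Delta)\to0$, then $\Psi^*\mu=0$. Since $\mu$ has full support, $\Psi$ is constant. This gives $\varepsilon_N\to0$. ∎

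## 4. Limit measures: Proof of Proposition 2.1

### 4.1. Pieces of the curve

We remove the point $\infty$ and cut the arc into countably many short arcs. We may thus assume that $\gamma:[0,1]\to\mathbb C$ is as short as we wish, and that
$$\omega_k:=\sup_{|t-t'|\le2^{-k}}\left|\frac{\gamma'(t')}{\gamma'(t)}-1\right|\le\frac1{10}\qquad(k\ge0).$$
Note that $\omega_k\to0$.

Let $\mathcal D_k$ be the partition of $[0,1)$ into the dyadic intervals $I=[t_I,t_I+2^{-k})$. For $I\in\mathcal D_k$, define
$$\ell_I(w)=\gamma(t_I)+2^{-k}\gamma'(t_I)\,w.$$
For $s\in[0,1]$ we can write
$$\gamma(t_I+2^{-k}s)=\ell_I(w_I(s)),\qquad |w_I(s)-s|\le\omega_k,\qquad|w_I'(s)-1|\le\omega_k. \tag{3}$$
If $I'$ is one half of $I$, then $\ell_{I'}(\Delta)\subset\ell_I(\Delta)$.

Let $n(I)$ be the largest integer $n$ with $d^n\mu(\ell_I(\Delta))\le1/2$. As $\gamma$ is short, $n(I)\ge0$. For $0\le j\le n(I)$, the map $\Psi_{I,j}=f^j\circ\ell_I$ lies in $\mathcal K$, and
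$$\Psi_{I,j}^*\mu(\Delta)\le d^{\,j-n(I)}. \tag{4}$$

Given $t\in[0,1)$, put $z_j=f^j(\gamma(t))$. Let $I_k\in\mathcal D_k$ be the interval containing $t$, and set $n_k=n(I_k)$ and $n_{-1}=-1$. The sequence $(n_k)$ is non-decreasing, and $n_k\ge ck-C$ by (1). For $j\ge0$, define $k(j)$ by
$$n_{k(j)-1}<j\le n_{k(j)}.$$
Then $k(j)\to\infty$ and $k(j)\le C(j+1)$.

The *piece at time $j$*, together with its past, is
$$\hat\Psi^j=(\Psi^j_i)_{i\ge0}\in\mathcal K^{\mathbb N},\qquad \Psi^j_i=\Psi_{I_{k(j)},\,j-i}.$$
Here, and in $z_{j-i}$, a negative index $j-i$ is to be replaced by $0$.

### 4.2. A law of large numbers

We compare the orbit with its pieces by a second moment argument, of the kind used in [CE, FSU, HS].

**Lemma 4.1.** *Fix $N\ge1$, $i\ge0$ and $A\ge0$. Let $\phi_k$ be Lipschitz functions on $\hat{\mathbb C}$ such that*
$$\|\phi_k\|_\infty\le C\log(k+2),\qquad \operatorname{Lip}\phi_k\le C(k+1)^A,\qquad\omega_k\operatorname{Lip}\phi_k\to0.$$
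*Then, for almost every $t$,*
$$\frac1n\sum_{\substack{0\le j<n\\ j>n_{k(j)}-N}}\Big(\phi_{k(j)}(z_{j-i})-\int\phi_{k(j)}\,d\lambda_{\Psi^j_i}\Big)\longrightarrow0.$$

*Proof.* Let $T_k$ be the set of integers $j$ with $\max(n_{k-1},n_k-N)<j\le n_k$. It has at most $N$ elements and depends only on $I_k$. Regard $t$ as a uniform random variable, and set
$$X_k=\sum_{j\in T_k}\phi_k(z_{j-i}),\qquad Y_k=X_k-\mathbb E(X_k\mid\mathcal D_k).$$
By (3) and Lemma 3.5,
$$\mathbb E(X_k\mid\mathcal D_k)=\sum_{j\in T_k}\int\phi_k\,d\lambda_{\Psi_i^j}+O(\omega_k\operatorname{Lip}\phi_k). \tag{5}$$
For the same reasons, $Y_k$ is $C(k+1)^A2^k$-Lipschitz on each interval of $\mathcal D_k$.

If $l\ge k$, then $Y_l$ has mean zero on each interval of $\mathcal D_l$. Hence
$$|\mathbb E(Y_kY_l)|\le C\log^2(l+2)\,\min\big(1,(k+1)^A2^{k-l}\big).$$
Summing gives $\mathbb E\big(\sum_{k<K}Y_k\big)^2\le CK\log^3K$ for $K\ge2$. By Chebyshev's inequality and the Borel–Cantelli lemma, $\sum_{k<K}Y_k=o(K)$ almost surely along the squares $K$. Since $|Y_k|\le C\log(k+2)$, the same holds along all integers.

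Take $K=k(n)\le C(n+1)$. The sum in the statement consists of the blocks $T_k$ with $k<K$, and of at most $N$ further terms of size $O(\log K)$. We conclude by (5). ∎

### 4.3. Most pieces are macroscopic

The next proof uses the shadow argument of Przytycki–Rohde [PRo]. It relies on an estimate of Denker–Przytycki–Urbański [DPU]: for every orbit in $J$ and every $n\ge1$,
$$\sum_{i<n}\log^+\frac1{\operatorname{dist}(z_i,\mathrm{Crit}(f))}\le Cn, \tag{6}$$
once at most $2d-2$ terms are deleted from the sum.

**Lemma 4.2.** *For every $\varepsilon>0$ there is $c_\varepsilon>0$ such that, for every $t$, the set of $j$ with $\operatorname{diam}\Psi_0^j(\Delta')<c_\varepsilon$ has upper density at most $\varepsilon$.*

*Proof.* Take the radius $r$ in the TCE condition small. Then all components of all the sets $f^{-n}(B(z,r))$ are uniformly small, and hence, by induction on $n$, simply connected.

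Let $U_j$ be the component of $f^{-j}(B(z_j,r))$ containing $z_0$. The degree of $f^j$ on $U_j$ is at most $d^{M_j}$, where
$$M_j=\#\{i<j:\ \operatorname{dist}(z_i,\mathrm{Crit}(f))\le\theta^{j-i}\}.$$
An index $i$ contributes to at most $\log^+(1/\operatorname{dist}(z_i,\mathrm{Crit}(f)))/|\log\theta|$ of the numbers $M_j$. Each index deleted in (6) contributes to at most $n$ of those with $j<n$. Thus $\sum_{j<n}M_j\le Cn$. It therefore suffices to fix $M$, and to bound $\operatorname{diam}\Psi^j_0(\Delta')$ from below for large $j$ with $M_j\le M$.

Let $\varphi:\mathbb D\to U_j$ be a Riemann map with $\varphi(0)=z_0$, and let $b=f^j\circ\varphi$. Identify $B(z_j,r)$ with $\mathbb D$ by a rotation of the sphere and a dilation. Then $b$ is a Blaschke product of degree at most $d^M$ that fixes $0$. These Blaschke products form a compact family of non-constant maps, so
$$\operatorname{diam}b(\eta\mathbb D)\ge c(M,\eta)>0\qquad(0<\eta<1). \tag{7}$$
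By the Schwarz lemma and (1), there is $\eta_1=\eta_1(M)>0$ with
$$d^j\mu(\varphi(\eta_1\mathbb D))=b^*\mu(\eta_1\mathbb D)\le Cd^M\eta_1^a\le1/2.$$

Put $k=k(j)$. Since $j>n_{k-1}$, we have $d^j\mu(\ell_{I_{k-1}}(\Delta))>1/2$. So the disc $\ell_{I_{k-1}}(\Delta)$, which contains $z_0$, is not contained in $\varphi(\eta_1\mathbb D)$. By Koebe's theorem the latter set contains $D(z_0,\eta_1|\varphi'(0)|/4)$. Hence $|\varphi'(0)|\le C2^{-k}/\eta_1$.

By (3), the set $\ell_{I_k}(\Delta')$ contains $D(z_0,c2^{-k})$. By Koebe's distortion theorem, it therefore contains $\varphi(\eta_2\mathbb D)$, where $\eta_2>0$ is independent of $j$ and $t$. Thus $\Psi_0^j(\Delta')\supset b(\eta_2\mathbb D)$, and (7) gives the required bound. ∎

### 4.4. Passing to the limit

Fix $t$ such that Lemma 4.1 holds for all $N$, all $i$, and all constant sequences $\phi_k=\phi$, with $\phi$ in a countable dense family of Lipschitz functions. By (3) and (4), each term omitted from the sum in that lemma is at most $\varepsilon_N\operatorname{Lip}\phi$ in absolute value. Letting $N\to\infty$, we see that the restriction $j>n_{k(j)}-N$ can be dropped.

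Let $\nu\in\mathcal L(\gamma(t))$. Along a subsequence realizing $\nu$, we may assume that
$$\frac1n\sum_{j<n}\delta_{\hat\Psi^j}\longrightarrow\hat Q\quad\text{on }\mathcal K^{\mathbb N}.$$
The preceding paragraph gives
$$\nu=\int\lambda_{\Psi_i}\,d\hat Q(\hat\Psi)\qquad\text{for every }i\ge0. \tag{8}$$
For $\hat Q$-almost every $\hat\Psi=(\Psi_i)$, we have $f\circ\Psi_{i+1}=\Psi_i$. We also have $\operatorname{diam}\Psi_i(\Delta')\le\varepsilon_i$ by (4), and $\Psi_0$ is non-constant by Lemma 4.2.

Under $\hat Q\otimes\mathrm{Leb}$, the sequence $(\Psi_i(s))_{i\ge0}$ is a random backward orbit, and each of its terms has law $\nu$. Its law is therefore the natural extension of $\nu$. By the ergodic theorem, the limit
$$e=\lim_{n\to\infty}\frac1n\sum_{i<n}\delta_{\Psi_i(s)}$$
exists almost surely, and is the ergodic component of $\Psi_0(s)$. In particular, the conditional law of $\Psi_0(s)$ given $e$ is $e$.

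Since $\varepsilon_i\to0$, the measure $e$ depends on $\hat\Psi$ but not on $s$. Hence $e=\int\lambda_{\Psi_0}\,d\hat Q_e$, where $\hat Q_e$ is the conditional law of $\hat\Psi$ given $e$. So $e$ is almost surely an arc measure. ∎

## 5. Singular measures and jets: Proof of Proposition 2.2

We use the following special case of the main results of [DMMPR].

**Theorem 5.1** ([DMMPR, Theorems 1.1 and 1.2]). *Let $\mathbb G$ be a Carnot group with two-dimensional horizontal layer. Let $\rho$ be a finite measure on $\mathbb G$ that is singular with respect to Haar measure. Then there is a measurable field of horizontal lines $x\mapsto L_x$ with the following property.*

*Suppose that $\rho=\int\rho_\omega\,dQ(\omega)$, where each $\rho_\omega$ is absolutely continuous with respect to length on a countable union of horizontal $C^1$ arcs. Then, for almost every $\omega$, these arcs are tangent to $L_x$ at $\rho_\omega$-almost every $x$.*

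Here is how this form is obtained. The tangents to the arcs lie in the decomposability bundle $V(\rho,x)$, a homogeneous subgroup of $\mathbb G$. By [DMMPR, Theorem 1.2], Lipschitz functions are Pansu differentiable $\rho$-almost everywhere on the set where $V(\rho,x)=\mathbb G$. By [DMMPR, Theorem 1.1], the restriction of $\rho$ to that set is absolutely continuous, hence zero. Finally, a proper homogeneous subgroup contains at most one horizontal line.

Let $\mathcal J^k=\{(x,y_0,\dots,y_k)\}=\mathbb R^{k+2}$ be the space of $k$-jets of real functions of one variable. It is a Carnot group, namely the model filiform group, with $\mathcal J^0=\mathbb R^2$. Its Haar measure is Lebesgue measure, and its horizontal layer is spanned by
$$V_1=\partial_x+\sum_{i<k}y_{i+1}\partial_{y_i},\qquad V_2=\partial_{y_k}.$$
The $k$-jets of a smooth function $g$ form a horizontal curve with tangent $V_1+g^{(k+1)}(x)V_2$.

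*Proof of Proposition 2.2.* Fix $Q$ representing $\nu$, and put $\mathbb P=Q\otimes\mathrm{Leb}$. Almost surely, $s$ is neither a pole nor a critical point of $\Psi$. At most countably many directions are tangent to $C(\Psi,s)$ with positive probability. We may therefore choose Cartesian coordinates in $\mathbb C$ such that $C(\Psi,s)$ is almost surely the graph of an analytic function.

Let $\mathrm{jet}_k(\Psi,s)\in\mathcal J^k$ be the $k$-jet of this graph, and let $\rho_k$ be its law. For almost every $\Psi$, the map $s\mapsto\mathrm{jet}_k(\Psi,s)$ is a smooth horizontal immersion outside a finite set. Hence $\rho_k$ has a decomposition as in Theorem 5.1.

We prove by induction that $\rho_k$ is singular, and that $\mathrm{jet}_k(\Psi,s)$ is almost surely a measurable function of $\Psi(s)$. For $k=0$ this is the hypothesis, since $\rho_0=\nu$.

Assume both claims for $k$. By Theorem 5.1, the tangent direction $V_1+y_{k+1}V_2$ is almost surely a function of $\mathrm{jet}_k(\Psi,s)$. So $y_{k+1}$, and hence $\mathrm{jet}_{k+1}(\Psi,s)$, is a function of $\Psi(s)$. The measure $\rho_{k+1}$ is then carried by a measurable graph over $\mathbb R^2$. This graph has Lebesgue measure zero in $\mathbb R^{k+3}$, which completes the induction.

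An analytic germ is determined by its jets. We thus obtain a field $C_z$ that works for $Q$. If $Q'$ also represents $\nu$, apply the same argument to $(Q+Q')/2$. The resulting field works for both $Q$ and $Q'$, so it agrees with $C_z$ almost everywhere. ∎

## 6. Invariant germs are algebraic: Proof of Proposition 2.3

### 6.1. Complexification

Let $\mathcal G$ be the set of germs of irreducible complex analytic curves at points of $X$. Local normalizations give $\mathcal G$ the structure of a disjoint union of Riemann surfaces, on which $\pi_1$ and $\pi_2$ are meromorphic functions. The component of a germ is its full analytic continuation. A component is compact exactly when it is the normalization of an algebraic curve.

Since $F$ is a finite map, it induces a holomorphic map $F:\mathcal G\to\mathcal G$ with finite fibres.

The real germ $\iota(C_z)$ has a complexification $c_z\in\mathcal G$. If $C_z=C(\Psi,s)$, then $c_z$ is parametrized by $(\Psi,\tilde\Psi)$ near $s$. Let $R_z$ be the component of $c_z$. For $\nu$-almost every $z$,
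$$F(c_z)=c_{f(z)},\qquad F(R_z)\subset R_{f(z)}.$$
The reflection $(x,y)\mapsto(\bar y,\bar x)$ fixes $c_z$. So it induces an antiholomorphic involution $\mathsf r$ of $R_z$, and
$$\pi_2=\overline{\pi_1\circ\mathsf r}. \tag{9}$$

The sets of points $z$ used below can be described by the existence of a holomorphic disc, an entire curve or an algebraic curve with germ $c_z$, subject to Borel conditions. They are projections of Borel sets, and so are $\nu$-measurable.

**Lemma 6.1.** *For almost every $z$, the surface $R_z$ is not hyperbolic.*

*Proof.* The map $\pi_1$ is a local isomorphism at $c_z$. Take a tangent vector at $c_z$ whose image under $\pi_1$ has spherical length $1$. Let $\kappa(z)$ be its hyperbolic length in $R_z$, with $\kappa(z)=0$ if $R_z$ is not hyperbolic. By the Schwarz lemma,
$$\kappa(f^n(z))\,|Df^n(z)|\le\kappa(z).$$
Positive entropy implies $\chi(\nu)>0$, by Ruelle's inequality. So $\kappa(f^n(z))\to0$ almost everywhere. By Poincaré recurrence, $\kappa=0$ almost everywhere. ∎

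Thus $R_z$ is a sphere, a torus, $\mathbb C$ or $\mathbb C^*$.

### 6.2. Compactness

**Lemma 6.2.** *For almost every $z$, the surface $R_z$ is compact.*

*Proof.* If $R_z$ is compact, so is $R_{f(z)}$. Suppose the lemma fails. By ergodicity, there is then a forward invariant Borel set $E_0$ of full measure on which $F(c_z)=c_{f(z)}$ and $R_z$ is isomorphic to $\mathbb C$ or $\mathbb C^*$. Since $f$ is finite-to-one, the set $E=\bigcap_nf^n(E_0)$ is Borel, has full measure, and satisfies $f(E)=E$.

As $\chi(\nu)>0$, the system $(f,\nu)$ has a one-sided generating partition of finite entropy [PU, Chapter 11]. An invertible system with such a partition has zero entropy. So $f$ is not injective on $E$.

Choose $z\ne z'$ in $E$ with the same image $y$. Choose $w,w'\in E$ with $f^{n_*}(w)=z$ and $f^{n_*}(w')=z'$, where $n_*$ is given by Lemma 3.3. The iterate $F^{n_*+1}$ induces maps
$$g:R_w\to R_y,\qquad g':R_{w'}\to R_y,\qquad g(c_w)=g'(c_{w'})=c_y.$$
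Identify the three surfaces with $\mathbb C$ or $\mathbb C^*$. The maps $g$ and $g'$ have finite fibres, so they are rational functions by Picard's theorem.

The function $\pi_1$ on $R_w$ is not rational. Otherwise $\pi_2$ would also be rational, by (9). Then $c_w$ would be a germ of an algebraic curve, and $R_w$ would be compact. Hence $\pi_1$ has an essential singularity at a puncture of $R_w$.

Consider the algebraic curve
$$\{(\zeta,\zeta')\in R_w\times R_{w'}:\ g(\zeta)=g'(\zeta')\}.$$
Let $S$ be the normalization of an irreducible component through $(c_w,c_{w'})$. It is a compact Riemann surface with finitely many points removed. Define $u=\pi_1(\zeta)$ and $v=\pi_1(\zeta')$ on $S$. Then
$$f^{n_*+1}\circ u=f^{n_*+1}\circ v.$$
The coordinate $\zeta$ is non-constant, so it maps the compactification of $S$ onto $\hat{\mathbb C}$. Therefore $u$ has an essential singularity at a puncture of $S$.

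By Lemma 3.3, $f^{n_*}\circ u=f^{n_*}\circ v$ on $S$. Evaluating above $(c_w,c_{w'})$ gives $z=z'$, a contradiction. ∎

### 6.3. End of the proof

For almost every $z$, the surface $R_z$ has genus at most $1$ and is the normalization of an algebraic curve $Z_z$ through $\iota(z)$. By (9), the two projections have the same degree. So $\beta_{Z_z}$ has total mass zero.

Since $\mu$ and $\tilde\mu$ have continuous potentials, we can write $\beta_{Z_z}=dd^c\psi_z$, where $\psi_z$ is continuous on $R_z$ and unique up to a constant. By (2), the function $\psi_{f(z)}\circ F-d\,\psi_z$ is constant. As $F:R_z\to R_{f(z)}$ is onto,
$$\operatorname{osc}\psi_{f(z)}=d\cdot\operatorname{osc}\psi_z,$$
where $\operatorname{osc}=\max-\min$. By Poincaré recurrence, $\operatorname{osc}\psi_z=0$ almost everywhere. Hence $Z_z$ is special and $z\in\mathcal C_f$. ∎

## 7. No mass on the special curves: Proof of Proposition 2.4

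We may assume that special curves exist. The logarithm of their defining equation will serve as an additive Margulis function. We keep the notation of Section 4, and note that now $\omega_k=O(2^{-\alpha k})$.

### 7.1. A cocycle

Let $P(x,y)$ be a squarefree bihomogeneous polynomial on $\mathbb C^2\times\mathbb C^2$ defining the union of the special curves. Its bidegree has the form $(l,l)$. Let $\mathbf f:\mathbb C^2\to\mathbb C^2$ be a homogeneous lift of $f$, and let $\tilde{\mathbf f}$ have the conjugate coefficients. By Lemma 3.4(2), there is a polynomial $G$ with
$$P(\mathbf f(x),\tilde{\mathbf f}(y))=P(x,y)\,G(x,y).$$

The critical locus of $F$ consists of horizontal and vertical lines, and these are not special. So the left side vanishes to order exactly one along each special curve. Therefore *no component of $\{G=0\}$ is special*.

For $z\in\hat{\mathbb C}$ with homogeneous coordinates $x$, put
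$$p(z)=\frac{|P(x,\bar x)|}{\|x\|^{2l}},\qquad q(z)=\frac{|G(x,\bar x)|\,\|x\|^{2l}}{\|\mathbf f(x)\|^{2l}}.$$
These functions are Lipschitz, and their squares are real-analytic. They satisfy
$$\{p=0\}=\mathcal C_f,\qquad p\circ f=p\,q. \tag{10}$$

**Lemma 7.1.** *Let $e$ be an atom-free ergodic invariant probability measure with $\log q\in L^1(e)$. If $e(\mathcal C_f)=0$, then $\int\log q\,de=0$. If $e(\mathcal C_f)=1$, then $\int\log q\,de=\chi(e)>0$.*

*Proof.* An integrable function of the form $\psi\circ f-\psi$, with $\psi$ finite and measurable, has integral zero. This follows from the ergodic theorem and recurrence. In the first case, apply this to $\psi=\log p$.

In the second case, define
$$\xi(z)=\limsup_{w\to z}\frac{p(w)}{\operatorname{dist}(w,z)}<\infty\qquad(z\in\mathcal C_f).$$
For all but finitely many $z\in\mathcal C_f$, the point $\iota(z)$ is a smooth point of $\{P=0\}$. At such a point $\xi(z)>0$, because the tangent plane of $\iota(\hat{\mathbb C})$ spans the tangent space of $X$ over $\mathbb C$.

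Since $f$ is conformal, (10) gives $\xi(f(z))\,|Df(z)|=\xi(z)\,q(z)$ at non-critical points of $\mathcal C_f$. Now take $\psi=\log\xi$. ∎

### 7.2. Uniform integrability along pieces

As $f$ is semi-hyperbolic, the measure $\mu$ is doubling on $J=\hat{\mathbb C}$ [RL]. So there is $N$ such that $n_k-n_{k-1}\le N$ for all $k$ and all $t$.

Let $\mathcal A\subset\mathcal K$ be the compact set of all limits of maps $\Psi_{I,j}$ with $n(I)-N\le j\le n(I)$, as the length of $I$ tends to $0$.

**Lemma 7.2.** *Every $\Psi\in\mathcal A$ extends to a non-constant meromorphic function on $\mathbb C$, and $q\circ\Psi$ does not vanish identically on $[0,1]$.*

*Proof.* By doubling, the approximating maps satisfy $\Psi_{I,j}^*\mu(\Delta')\ge c$. So $\Psi$ is not constant.

Fix $R>0$, and let $I^*$ be the dyadic interval $i$ levels above $I$. By (3), we can choose $i$, depending only on $R$, such that $\ell_I(D(0,R))\subset\ell_{I^*}(\Delta')$. Since $j\le n(I^*)+iN$, we have
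$$\Psi_{I,j}=f^{j'}\circ\Phi\circ\ell_{I^*}^{-1}\circ\ell_I$$
with $\Phi\in\mathcal K$ and $0\le j'\le iN$. The approximating maps are thus normal on every disc, and $\Psi$ extends to $\mathbb C$.

Suppose that $q\circ\Psi$ vanishes on $[0,1]$. Then the entire curve $(\Psi,\tilde\Psi)$ lies in an irreducible component $Z$ of $\{G=0\}$. The normalization of $Z$ receives a non-constant map from $\mathbb C$, so it has genus at most $1$. Also $F(Z)\subset\{P=0\}$, so $F(Z)$ is special. By Lemma 3.4(3), $Z$ is special, which contradicts §7.1. ∎

**Lemma 7.3.** *There are $\delta>0$ and a closed neighbourhood $\mathcal U$ of $\mathcal A$ in $\mathcal K$ such that*
$$\lambda_\Psi\{q<\varepsilon\}\le C\varepsilon^\delta\qquad(\Psi\in\mathcal U,\ \varepsilon>0).$$
*Consequently, $L(\Psi)=\int\log q\,d\lambda_\Psi$ is finite and continuous on $\mathcal U$.*

*Proof.* The analytic function $s\mapsto q^2(\Psi(s))$ depends continuously on $\Psi$ in $C^\infty[0,1]$. For $\Psi\in\mathcal A$, it vanishes to finite order at every point, by Lemma 7.2.

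By compactness, there are $\mathcal U$, an integer $k_0$, and a finite partition of $[0,1]$ into intervals with the following property. For every $\Psi\in\mathcal U$, on each of these intervals, one of the derivatives of $q^2\circ\Psi$ of order at most $k_0$ is at least $c$ in absolute value. Van der Corput's sublevel set estimate now gives the bound.

The bound shows that $\log q$ is uniformly integrable for the measures $\lambda_\Psi$ with $\Psi\in\mathcal U$. The claim on $L$ follows. ∎

### 7.3. End of the proof

Put $A=2/\delta$ and $\phi_k=\log\max(q,(k+1)^{-A})$. For large $k$, all pieces $\Psi_0^j$ with $k(j)=k$ lie in $\mathcal U$. Consider the set of $t$ for which $q(z_j)<(k+1)^{-A}$ for some $j$ with $k(j)=k$. By (3) and Lemma 7.3, its measure is at most
$$C\big((k+1)^{-A}+\omega_k\big)^\delta.$$
This bound is summable in $k$. So for almost every $t$ we have $\phi_{k(j)}(z_j)=\log q(z_j)$ for all large $j$.

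Fix such a $t$. We also require the conclusions of §4.4, and that of Lemma 4.1 for $(\phi_k)$ with $i=0$. By our choice of $N$, no index is omitted in that lemma.

Assume that the orbit $(z_j)$ misses $\mathcal C_f$. Then $p(z_j)$ and $q(z_j)$ are positive for all $j$, by (10). Choose $j_0$ such that $\Psi^j_0\in\mathcal U$ for $j\ge j_0$. Using (10), Lemma 4.1 and the inequality $\phi_k\ge\log q$, we get
$$\frac{\log p(z_n)-\log p(z_0)}n=\frac1n\sum_{j<n}\log q(z_j)\ \ge\ \frac1n\sum_{j_0\le j<n}L(\Psi^j_0)-o(1).$$
The upper limit of the left side is at most $0$, because $p$ is bounded.

Let $\nu\in\mathcal L(\gamma(t))$, and pass to the limit along the subsequence that defines $\hat Q$. By (8) and Lemma 7.3, we have $\log q\in L^1(\nu)$ and
$$\int\log q\,d\nu=\int L(\Psi_0)\,d\hat Q\le0.$$

Almost every ergodic component $e$ of $\nu$ is atom-free, by Proposition 2.1. Since $\mathcal C_f$ is forward invariant, $e(\mathcal C_f)$ is $0$ or $1$. By Lemma 7.1, the components with $e(\mathcal C_f)=0$ contribute zero to the last integral, and the others contribute positively. The latter therefore have total weight zero, and $\nu(\mathcal C_f)=0$. ∎

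## 8. Proofs of the applications

*Proof of Theorem 1.1.* The map $f$ is semi-hyperbolic and $J=\hat{\mathbb C}$. The set $\mathcal C_f$ has the stated properties, by Lemma 3.4.

Suppose the non-generic points of $\gamma$ have positive length. By Theorem 1.6(2), there is $n$ such that $\gamma$ meets the real algebraic set $f^{-n}(\mathcal C_f)$ in positive length. Since $\gamma$ is analytic, it is contained in that set. Each $f^{-n}(\mathcal C_f)$ is a proper real algebraic set, so it contains only finitely many circles. ∎

*Proof of Theorem 1.2.* Integrable maps form a null set in $\mathrm{Rat}_d$. By Theorem 1.6(1), it suffices to show that almost every non-integrable map has no special curve.

Suppose that $f$ has one. By Lemma 3.4, some special curve $Z$ is fixed by an iterate $F^k$. The induced self-map of its normalization has degree $d^k\ge2$, so it has infinitely many repelling periodic points. Choose one at which $\pi_1$ and $\pi_2$ are unramified. Comparing multipliers, we find $n$ and repelling fixed points $x,y$ of $f^n$ such that
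$$(f^n)'(x)=\overline{(f^n)'(y)}. \tag{11}$$

Locally on $\mathrm{Rat}_d$, the two multipliers in (11) are holomorphic functions of $f$, and countably many such local pairs cover all cases. If (11) held on a set of positive measure for one pair, it would hold identically. Both multipliers would then be constant, and the first would equal some $\Lambda$ with $|\Lambda|>1$.

Having a fixed point of $f^n$ with multiplier $\Lambda$ is a Zariski closed condition on $f$. Since $\mathrm{Rat}_d$ is irreducible, it would hold for every $f$. But it fails for $z^d+c$ with $|c|$ large: the point $\infty$ has multiplier $0$, and the multipliers of all other fixed points of the $n$-th iterate tend to infinity with $c$. So (11) can hold only on a null set of maps. ∎
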